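\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\del}{\partial}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title{Unbounded SYZ mirror pairs and connected sums of $S^3\times S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
We show that simply connected symplectic Calabi--Yau $6$-manifolds with a smooth Lagrangian torus fibration have unbounded Betti numbers. For every $b\geq0$ and all large $a$, we construct an integral affine structure with simple singularities on $S^3$ whose two SYZ compactifications have $(b_2,b_3)=(a,2b+2)$ and $(b,2a+2)$. The case $b=0$ gives symplectic SYZ mirrors to the manifolds $\#_k(S^3\times S^3)$ of Reid's fantasy, for every $k\geq141$.
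\end{abstract}

\maketitle

\section{Introduction}
Homological mirror symmetry (HMS) \cite{Kon} predicts that the symplectic geometry of a Calabi--Yau manifold $X$ is equivalent to the complex geometry of a partner $\breve X$. It does not say which manifolds have a partner.

The Strominger--Yau--Zaslow (SYZ) conjecture \cite{SYZ} offers a recipe: fiber $X$ by Lagrangian tori and dualize them. In the approach of Kontsevich--Soibelman \cite{KS} and Gross--Siebert \cite{GS06,GS11}, one starts from the base $B$, which has an integral affine structure on the complement $B_0$ of a discriminant $\Delta$. Write $\Lambda$ for the lattice of integral tangent vectors on $B_0$, and $i\colon B_0\to B$ for the inclusion. In dimension three, Gross and Casta\~no-Bernard--Matessi showed how to recover the total spaces. We need only the case without negative vertices, which is recalled in Section~\ref{sec:affine}.

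\begin{theorem}[{\cite[Section 2]{Gro1}, \cite[Theorem 4.19]{CBM1}}]\label{thm:known}
Let $B$ be a closed oriented integral affine $3$-manifold with simple singularities, all of whose vertices are positive. The dual torus bundles $T^*B_0/\Lambda^\vee$ and $TB_0/\Lambda$ compactify to fibrations
\[
X(B)\xrightarrow{\ f\ }B\xleftarrow{\ \breve f\ }\breve X(B)
\]
of closed topological $6$-manifolds with the following properties.
\begin{itemize}
\item[(1)] Both have a section, and the preimages of $\Delta$ have codimension two. A fiber over a vertex has Euler characteristic $1$ for $f$ and $-1$ for $\breve f$. All other fibers have Euler characteristic $0$.
\item[(2)] For every field $\bF$, we have $R^pf_*\bF=i_*(\wedge^p\Lambda\otimes\bF)$ and $R^p\breve f_*\bF=i_*(\wedge^p\Lambda^\vee\otimes\bF)$.
\item[(3)] $X(B)$ is a smooth symplectic manifold, and $f$ is a $C^\infty$ Lagrangian fibration whose critical set has codimension four.
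\end{itemize}
\end{theorem}

The bases that come from projective degenerations carry a polarization, that is, a multivalued convex function. The fanifolds of Gammage--Shende \cite{GaS} do without it: they give HMS at large volume for unions of toric varieties whose moment polytopes need not glue. Morimura \cite{Mor} constructed fibrations on the associated Weinstein manifolds, including a dual fibration when the polytopes do glue. One would like to know how many smooth compact mirror pairs are gained by giving up the polarization. In real dimension four there is no new topology, since a Lagrangian torus fibration over $S^2$ with nodal fibers has a K3 surface as its total space \cite{LS}. In real dimension six, it was not known, as far as we are aware, whether the Betti numbers of a simply connected $X(B)$ are bounded. We prove that they are not.

\begin{theorem}\label{thm:main}
For every $b\geq0$ there is an integer $a_0(b)$ with the following property. For every $a\geq a_0(b)$, there is an integral affine structure $B$ with simple singularities on $S^3$, having $2(a-b)$ vertices, all positive, such that:
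\begin{itemize}
\item[(1)] $X(B)$ and $\breve X(B)$ are simply connected and have torsion free homology, and $c_1(X(B))=0$;
\item[(2)] $b_2(X(B))=a$ and $b_3(X(B))=2b+2$;
\item[(3)] $b_2(\breve X(B))=b$ and $b_3(\breve X(B))=2a+2$.
\end{itemize}
One may take $a_0(0)=140$.
\end{theorem}

The case $b=0$ bears on an older problem. Following Clemens, Friedman \cite{Fri} contracted rational curves generating the second homology of a Calabi--Yau threefold and smoothed the result. He obtained complex structures with trivial canonical bundle on $\#_k(S^3\times S^3)$ for all large $k$, and Lu--Tian \cite{LT} extended this to all $k\geq2$. Reid \cite{Rei} proposed that these non-K\"ahler manifolds connect the moduli spaces of Calabi--Yau threefolds. Smith--Thomas--Yau \cite{STY} introduced symplectic conifold transitions in order to look for the mirror of this picture. We find mirrors in the sense of SYZ.

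\begin{theorem}\label{thm:Reid}
For every $k\geq141$, there is a closed simply connected symplectic $6$-manifold $X_k$ with $c_1=0$, $b_2=k-1$ and $b_3=2$, and a $C^\infty$ Lagrangian torus fibration $X_k\to S^3$, whose dual fibration has total space homeomorphic to $\#_k(S^3\times S^3)$. The base admits no polarization.
\end{theorem}

Symplectic Calabi--Yau $6$-manifolds with unbounded Betti numbers were constructed by Fine--Panov \cite{FP1,FP2}, and further examples by Akhmedov \cite{Akh}. Complex ones with unbounded $b_2$ were constructed by Hashimoto--Sano \cite{HS}. These constructions do not supply a Lagrangian torus fibration or a dual.

Our proof uses several known ideas. Like the base of Schoen's threefold \cite{Gro2}, $B$ is glued from two solid tori. Twisting the gluing by a large matrix is an affine analogue of the method of \cite{HS}. Here the twist forces a large grid of singular circles into the neck between the solid tori. We then smooth crossings of the discriminant. This is a tropical conifold transition as in \cite{CBM2}, and we follow Friedman's strategy of using it to remove second homology. Crossings in the neck cannot remove the classes that come from the solid tori. To reach these, we pull singular circles out of the solid tori by nodal slides \cite{Sym}, using different slides over different points of the core circle.

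We do not prove HMS for these pairs, and the fibrations are not claimed to be special Lagrangian. We do not know whether $X_k$ is K\"ahler, so the finiteness problem for projective Calabi--Yau threefolds is not affected. It would be interesting to find a maximal degeneration of Friedman's threefolds with dual intersection complex $B$, and to deform the equivalence of \cite{GaS} along it.

\section{Affine manifolds with singularities}\label{sec:affine}
An integral affine structure is an atlas with transition maps in $GL_n(\bZ)\ltimes\bR^n$. Throughout, $\bF$ is an arbitrary field and
\[
\cF=i_*(\Lambda^\vee\otimes\bF).
\]

\subsection{Layers}
\begin{definition}
Let $U\subset\bR^2$ be convex. A convex piecewise affine function $\varphi$ on $U$ with integral slopes is \emph{nodal} if near each point it is one of
\[
0,\qquad \max(0,x),\qquad \max(0,x,y),\qquad \max(0,x)+\max(0,\lambda),
\]
up to integral affine coordinate changes and addition of affine functions with integral slope. Here $\lambda$ is a primitive integral linear form not proportional to $x$. Points of the last type are \emph{crossings}. Separating the two branches at each crossing turns the corner locus of $\varphi$ into a trivalent graph $C_\varphi$. A \emph{height} with values in an interval $I$ is a continuous function $h\colon C_\varphi\to I$ that takes different values at the two points over each crossing. It embeds $C_\varphi$ as a graph $\Delta\subset U\times I$.
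\end{definition}

\begin{definition}
Let $\varphi$ be nodal, $h$ a height and $g\colon U\to\bR$ continuous. The \emph{layer} $(\varphi,g,h)$ is $U\times I$ with the following integral affine structure outside $\Delta$. Near $w\in U$, write $\varphi$, up to an affine function, as a sum with one term for each point of $C_\varphi$ over $w$. For $(w,t)\notin\Delta$, let $\varphi_-$ be the sum of the terms whose height is less than $t$. Then
\[
(x,\ y,\ t+g+\varphi_-)
\]
are affine coordinates near $(w,t)$.
\end{definition}

The \emph{vertical vector} $\del_t$ and the covectors $dx,dy$ are parallel on a layer. The monodromy around an edge with primitive conormal $n\in\bZ\,dx\oplus\bZ\,dy$ acts on vectors and covectors by
\begin{equation}\label{eq:monodromy}
v\mapsto v\pm n(v)\del_t,\qquad \zeta\mapsto\zeta\mp\zeta(\del_t)\,n .
\end{equation}
Reversing $t$ turns a layer into a layer with the same $\varphi$.

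\begin{definition}
Let $B$ be a $3$-manifold with an integral affine structure outside a graph $\Delta$. It has \emph{simple singularities with positive vertices} if every point of $\Delta$ has a neighborhood isomorphic to an open subset of a layer.
\end{definition}

\begin{remark}\label{rmk:smooth}
These are the edge and positive vertex models of \cite[Section 3]{CBM1}. There one also asks that the height, read in affine coordinates, be smooth. A small change of $h$ achieves this, and we make such a change at the end of the construction. We allow components of $\Delta$ that are circles. The constructions behind Theorem~\ref{thm:known} glue local models along edges, so they apply to circles as well. No circle occurs when $b=0$.
\end{remark}

\subsection{Torsors on layers}
On a layer, pairing with $\del_t$ gives a map $\ev\colon\cF\to\bF$. Its kernel is the constant sheaf $\bF\,dx\oplus\bF\,dy$. It is surjective outside $\Delta$, and by \eqref{eq:monodromy} it vanishes on the stalks along $\Delta$. An $\cF$-torsor $\cT$ therefore induces an $\bF$-torsor $\ev(\cT)$ with a \emph{canonical section} along $\Delta$, namely the image of any local section of $\cT$.

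Suppose that $\sigma$ is a section of $\ev(\cT)$ extending the canonical section. Then the local sections of $\cT$ that map to $\sigma$ form a torsor $\cT^\sigma$ under the constant sheaf $\bF\,dx\oplus\bF\,dy$.

\begin{lemma}\label{lem:layer}
Let $Q$ be a layer with $\Delta\neq\emptyset$. Then $H^0(Q,\cF)=\bF\,dx\oplus\bF\,dy$. If $\Delta$ is connected, then $H^1(Q,\cF)=0$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:monodromy}. Let $\cT$ be an $\cF$-torsor. Since $Q$ is contractible, $\ev(\cT)$ is trivial. Since $\Delta$ is connected, the canonical section extends to a section $\sigma$. The torsor $\cT^\sigma$ is again trivial, so $\cT$ has a section.
\end{proof}

\subsection{The hexagon}\label{sec:hexagon}
The following affine surface is the one attached to the del Pezzo surface of degree six in \cite{CPS}. Let $v_j\in\bZ^2$, $j\in\bZ/6$, be defined by
\begin{equation}\label{eq:hexagon}
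v_0=(1,0),\qquad v_1=(0,1),\qquad v_{j-1}+v_{j+1}=v_j .
\end{equation}
They are the vertices of a hexagon $P$. Let $v\colon\bR/6\bZ\to\del P$ be their piecewise linear interpolation. Form $D$ by attaching to $P$ along $v$ the \emph{collar} $(\bR/6\bZ)\times[0,\infty)$, with coordinates $(s,t)$. The \emph{nodes} of $D$ are the points $n_j=v(j+\frac12)$.

The $j$-th chart of $D$ is defined on the union of $\Int(P)$, the set $\{|s-j|<1,\ t>0\}$ and the set $\{|s-j|<\frac12,\ t=0\}$. It is the identity on $P$, and it is $(s,t)\mapsto v(s)+tv_j$ on the collar. Let $(\alpha,\beta)$ be the coordinates of this chart with origin $v_j$ and basis $v_j-v_{j-1},\ v_j$. By \eqref{eq:hexagon}, on the collar
\[
\alpha=s-j,\qquad\beta=t-\max(0,s-j).
\]
Let $\kappa\colon\bR\to\bR$ be the piecewise linear interpolation of the values $\kappa(j)=j(j-1)/2$. The charts define an integral affine structure outside the nodes, with affine coordinates
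\begin{equation}\label{eq:collar}
(s,\ t-\kappa(s))
\end{equation}
on the open collar. The parallel vector $\del_t$ equals $v_j$ at the vertex $v_j$.

The node $n_{j-1}$ lies at $(\alpha,\beta)=(-\frac12,0)$. Near it, the $(j-1)$-st chart is
\begin{equation}\label{eq:node}
(\alpha-\max(0,\beta),\ \beta).
\end{equation}
Hence $D\times\bR$ is a layer near $\{n_{j-1}\}\times\bR$, with vertical coordinate $\alpha$ and with $\varphi=-g=\max(0,\beta)$. In particular, the vertical vector at $n_j$ is $v_{j+1}-v_j=-v_{j-1}$, up to sign.

\section{Slides and smoothings}

\subsection{Slides}
Suppose that an open subset of $B$ is a layer. A \emph{slide} changes its height on a compact set, through a path of heights. This is a family of nodal slides in the sense of \cite{Sym}. It changes $\Delta$ and the local system $\Lambda$ only by an isotopy, so it preserves the cohomology of $\cF$.

Let $z$ be the coordinate on the second factor of $D\times(\bR/6\bZ)$. We call the surfaces $D\times\{z\}$ \emph{slices}.

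\begin{lemma}\label{lem:finger}
Fix $j\in\bZ/6$, $c>0$ and an open interval $J\ni z_0$. There are two successive slides in $D\times(\bR/6\bZ)$, supported over $J$, with the following properties.
\begin{itemize}
\item[(1)] For $z$ near $z_0$, the circle $\{n_j\}\times(\bR/6\bZ)$ is moved to $s=j$, $t=c$. There it is an edge of a layer with vertical vector $\del_t$ and function $\max(0,s-j)$.
\item[(2)] Consider a vertical segment going up from this edge. Undoing the slides carries it to an arc in a slice that starts at $n_j$, crosses $\Int(P)$, leaves $P$ through $v_{j-1}$, and then stays in the open collar.
\end{itemize}
\end{lemma}
We call the moved circle the \emph{$j$-th finger}.

\begin{proof}
Work in the $j$-th chart and fix a small $\epsilon>0$. By \eqref{eq:node}, a thin neighborhood of the segment $\{\beta=0,\ -\frac12\leq\alpha\leq\epsilon\}$, times $J$, is a layer with vertical coordinate $\alpha$. Slide $n_{j-1}$ to $(\epsilon,0)$ over a smaller interval $J'\ni z_0$. Over $J'$, the affine coordinates near the origin are now \eqref{eq:node}.

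The vertical line of the node $n_j=(\frac12,-\frac12)$ runs along the edge of $P$ to the origin, in the direction $(-1,1)$. In the coordinates \eqref{eq:node}, it continues into $\beta>0$ as the line $\alpha-\beta=-\beta$. This is the ray $s=j$. A thin neighborhood of the edge and the ray, times $J'$, is therefore a layer whose vertical vector along the ray is $\del_t$. Sliding $n_j$ in this layer gives (1).

Undoing the second slide prolongs the vertical segment down the ray and along the edge to $n_j$. We push the part on the edge into $\Int(P)$. Undoing the first slide moves $n_{j-1}$ back along $\beta=0$, and drags the arc with it. The arc then leaves $P$ between $n_{j-1}$ and $v_{j-1}$, which gives (2).
\end{proof}

\subsection{Smoothings}
A \emph{box} in $B$ is a compact layer $Q=U\times I$ that meets $\Delta$, such that $\Delta$ misses its top and bottom and is transverse to its sides. Let $(\varphi,g,h)$ be its data.

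\begin{definition}
Let $\varphi'$ be a nodal function on $U$ that is close to $\varphi$, equals $\varphi$ near $\del U$, and has $C_{\varphi'}$ connected. Choose a height $h'$ equal to $h$ near $\del U$. Choose a smooth function $\chi$ on $I$ equal to $0$ near the bottom and to $1$ near the top. The \emph{smoothing} of $B$ in $Q$ replaces the structure on $Q$ by the pullback of the layer $(\varphi',g,h')$ under the embedding
\[
(w,t)\mapsto\bigl(w,\ t-\chi(t)(\varphi'-\varphi)(w)\bigr).
\]
\end{definition}

The third affine coordinate is still $t+g$ near the bottom and $t+g+\varphi$ near the top. So the structure is unchanged near $\del Q$, and the result again has simple singularities with positive vertices.

\begin{lemma}\label{lem:smoothing}
Let $B'$ be obtained from a closed $B$ by smoothings in disjoint boxes with union $Q$, and let $\cF'$ be its sheaf. Then
\[
H^1(B',\cF')\cong\ker\bigl(H^1(B,\cF)\to H^1(Q,\cF)\bigr).
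\]
\end{lemma}
\begin{proof}
Consider the exact sequence
\[
H^0(Q,\cF)\to H^1_c(B\setminus Q,\cF)\to H^1(B,\cF)\to H^1(Q,\cF)
\]
and the same sequence for $B'$. The two structures agree near the closure of $B\setminus Q$. By Lemma~\ref{lem:layer}, the first arrows of the two sequences coincide, and $H^1(Q,\cF')=0$.
\end{proof}

We use two kinds of smoothing.

\begin{example}\label{eg:crossing}
Let $r\geq2$ and $\varphi=\max(0,x)+\max(0,x+ry)$. Its Newton polygon is the parallelogram with vertices $(0,0),(1,0),(1,r),(2,r)$. For small $\delta>0$, put
\[
\varphi'=\max\bigl(0,\ \ 2x+ry,\ \ x+ly+\delta\,l(r-l)\ \ (0\leq l\leq r)\bigr).
\]
The new exponents are interior to the parallelogram, so $\varphi'=\varphi$ outside a small neighborhood of the origin. The function $l(r-l)$ is strictly concave, and it is positive for $0<l<r$. Hence the Newton subdivision consists of the $2r$ unimodular triangles joining $(0,0)$ or $(2,r)$ to a segment $[(1,l),(1,l+1)]$. Thus $C_{\varphi'}$ is connected and has $2r$ vertices.
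\end{example}

\begin{example}\label{eg:grid}
Let $m\geq2$. Suppose that the corner locus of $\varphi$ consists of $12$ lines $x=\mathrm{const}$ and $m$ lines $y=\mathrm{const}$, with all their crossings in $\Int(U)$. Up to an affine function,
\[
\varphi=\max_{0\leq k\leq12,\ 0\leq l\leq m}(kx+ly+c_{kl}),
\]
and the Newton subdivision consists of $12m$ unit squares.

Let $S\subset\{1,\dots,11\}\times\{1,\dots,m-1\}$ be a Young diagram containing the whole first row and the whole first column. Define $\varphi'$ by increasing the $c_{kl}$ with $(k,l)\in S$ by small generic amounts. The corresponding domains of linearity are compact in $\Int(U)$, so $\varphi'=\varphi$ near $\del U$. Each unit square with a corner in $S$ splits into two unimodular triangles. The other squares remain crossings.

The squares that split are the $m+11$ squares of the first row and column, and the $|S|$ squares whose lower left corner is in $S$. Those of the first row and column join all the lines, so $C_{\varphi'}$ is connected. It has $2(|S|+m+11)$ vertices. Since $|S|$ takes every value from $m+9$ to $11(m-1)$, half the number of vertices can be any integer in $[2m+20,\,12m]$.
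\end{example}

\section{Proof of Theorem~\ref{thm:main}}
Fix integers $r\geq2$ and $b\geq0$ such that $m=12r^2-b\geq2$.

\subsection{Base case}
We first build a structure $B^0$ on $S^3$ without vertices. On the torus $T=(\bR/6\bZ)^2$ with coordinates $(x,y)$, put
\[
s_1=x-ry,\quad z_1=x-(r+1)y,\qquad s_2=x+ry,\quad z_2=y .
\]
Each of the pairs $(s_1,z_1)$, $(s_2,z_2)$ and $(z_1,z_2)$ is a basis of the integral linear forms. The construction rests on the identity
\begin{equation}\label{eq:identity}
\tfrac12(s_1^2+s_2^2)=x^2+r^2y^2 .
\end{equation}

Choose distinct numbers $\xi_1,\dots,\xi_{12}$, and numbers $\eta_1<\dots<\eta_{12r^2}$, all in $(-\frac14,\frac14)$, with $\sum\xi_\nu=\sum\eta_l=0$. Define a nodal function on $\bR^2$ by
\[
\varphi=\sum_{\nu}6\kappa\Bigl(\frac{x-\xi_\nu}{6}\Bigr)+\sum_{l}6\kappa\Bigl(\frac{y-\eta_l}{6}\Bigr)+5x+6r^2y .
\]
Its corner locus is the grid of lines $x\in\xi_\nu+6\bZ$ and $y\in\eta_l+6\bZ$. The function $\kappa(s)-s(s-1)/2$ is $1$-periodic. So $\varphi$ equals $x^2-x+r^2y^2$ up to a $6\bZ^2$-periodic function. By \eqref{eq:identity}, the same is true of $\kappa(s_1)+\kappa(s_2)$. Hence
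\[
p=\varphi-\kappa(s_1)-\kappa(s_2)
\]
is a function on $T$.

Consider the layer over $\bR^2$ with function $\varphi$ and $g=-\kappa(s_1)$. Give the lines $x=\mathrm{const}$ height $2$, and the lines $y=\mathrm{const}$ height $3$. Translations by $6\bZ^2$ change $\varphi$ and $g$ by affine functions with integral slope, so the structure descends to $T\times\bR$. Its discriminant consists of $12$ \emph{$x$-circles} and $12r^2$ \emph{$y$-circles}. We call the $y$-circles with $l\leq b$ \emph{free}.

Fix $L>6+\max p$ and define the \emph{neck}
\[
N=\{0<t<L-p\}\subset T\times\bR .
\]
For $t<2$, the functions $(s_1,\ t-\kappa(s_1),\ z_1)$ are affine coordinates. For $t>3$, the third coordinate of the layer is $t-\kappa(s_1)+\varphi=t+p+\kappa(s_2)$. So with $t_2=L-p-t$, the functions $(s_2,\ t_2-\kappa(s_2),\ z_2)$ are affine coordinates there.

By \eqref{eq:collar}, each end of $N$ is a collar of $D\times(\bR/6\bZ)$. We attach two solid tori $K_1,K_2\cong P\times(\bR/6\bZ)$ accordingly, so that $z_e$ is the circle coordinate on $K_e$. This gives
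\[
B^0=K_1\cup N\cup K_2 .
\]
The two meridians are $z_1=\mathrm{const}$ and $z_2=\mathrm{const}$. They form a basis of $H_1(T)$, so $B^0$ is a $3$-sphere.

\subsection{General case}
Number the twelve pairs $(e,j)\in\{1,2\}\times\bZ/6$ by $\nu=1,\dots,12$. For each $\nu$, the circles $s_e=j$ and $x=\xi_\nu$ in $T$ meet in $r$ points, whose $y$-coordinates are spaced by $6/r$. Choose one of them, $w_\nu$, whose $y$-coordinate has distance at least $1$ from $6\bZ$. Then
\[
z_e(w_\nu)\equiv-\xi_\nu/r\pmod{\tfrac1r\bZ}.
\]
So for each $e$, the six values $z_e(w_\nu)$ are distinct. Choose disjoint small intervals around them.

Apply Lemma~\ref{lem:finger} over these intervals. It moves the $j$-th finger of $K_e$ into the neck near $w_\nu$. We place it at $t=1$ over $w_\nu$ if $e=1$, and at $t=4$ if $e=2$. Call the result $B^1$.

In $B^1$ we choose thirteen disjoint boxes.
\begin{itemize}
\item For $\nu=1,\dots,12$, the box $Q_\nu$ lies over a small neighborhood of $w_\nu$. It meets the discriminant in one arc of the finger and one arc of the $\nu$-th $x$-circle. Its function is that of Example~\ref{eg:crossing}, after a translation and possibly $y\mapsto-y$.
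\item The box $Q_0$ lies over a rectangle in $(-\frac12,\frac12)^2$. The rectangle contains all crossings of the $x$-circles with the $m$ non-free $y$-circles, and it misses the free ones. The function of $Q_0$ is that of Example~\ref{eg:grid}.
\end{itemize}
Let $B$ be obtained by smoothing in all of these boxes. It has $2n$ vertices, all positive, and $n$ can be any integer in
\begin{equation}\label{eq:range}
[\,12r+2m+20,\ \ 12r+12m\,].
\end{equation}

\begin{lemma}\label{lem:coinvariants}
The monodromy coinvariants of $\Lambda$ and of $\Lambda^\vee$ on $B_0$ vanish.
\end{lemma}
\begin{proof}
By \eqref{eq:monodromy}, the vertical vector of every edge vanishes in the coinvariants of $\Lambda$. The conormal of every edge vanishes in those of $\Lambda^\vee$. The vertical vectors of the nodes in a slice of $K_e$ span the kernel of $dz_e$. The kernels of $dz_1$ and $dz_2$ together span $\Lambda$. The conormals of the $x$-circles and $y$-circles span the annihilator of $\del_t$. The conormals of the nodes in a slice of $K_1$ span the covectors of that slice, and one of these takes the value $1$ on $\del_t$.
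\end{proof}

\subsection{Cohomology of the base}
\begin{lemma}\label{lem:key}
For every field $\bF$, we have $H^1(B,\cF)\cong\bF^b$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:smoothing}, $H^1(B,\cF)$ is the space of classes of torsors on $B^1$ that have a section over every box. Undoing the slides, we regard it as a subspace $H\subset H^1(B^0,\cF)$.

\emph{Step 1: a map $\rho\colon H\to\bF^b$.}
Let $\cT$ represent a class in $H$. Let $G\subset N$ be the union of $Q_0$, the $x$-circles and the non-free $y$-circles. A section of $\cT$ over $Q_0$ shows that the canonical sections of $\ev(\cT)$ along these circles extend to one section over $G$. The set $G$ is connected and $\pi_1(G)\to\pi_1(N)$ is onto. So this section extends uniquely to a section $\sigma$ of $\ev(\cT)$ over $N$. Along the $l$-th free circle, the canonical section differs from $\sigma$ by a constant $\rho_l\in\bF$. This defines a linear map $\rho=(\rho_1,\dots,\rho_b)$.

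\emph{Step 2: $\rho$ is onto.}
The $l$-th free circle bounds the disk $M$ in the level set $z_2=\eta_l$ that consists of the annulus above the circle and a slice of $K_2$. This disk misses the boxes and the slides. The covector $dz_2=dy$ is a section of $\cF$ along $M$. On the complement of $\del M$, cut the trivial torsor along $M$ and reglue it by $dy$.

Near $\del M$, take the differential of the third affine coordinate below the circle, and continue it upward on both sides. It jumps by $\pm dy$ across $M$. So, up to sign, it is a local section of the reglued torsor, and the torsor extends over $\del M$. Its class lies in $H$. Since $\ev(dy)=0$, we have $\sigma=0$ for this torsor, and $\rho$ is $\pm$ the $l$-th basis vector.

It remains to show that $\cT$ is trivial when $\rho(\cT)=0$. In that case $\sigma$ extends the canonical section along every circle in $N$, so $\cT^\sigma$ is defined on all of $N$.

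\emph{Step 3: sections over slices.}
Fix a slice $P$ of $K_1$. The case of $K_2$ is the same after reversing $t$. We claim that $\cT$ has a section over the slice that maps to $\sigma$ on the adjacent collar.

Choose a section $\theta$ over $\Int(P)$. Continue it through $v_j$ into the collar, and let $\epsilon_j\in\bF$ be the difference between its image in $\ev(\cT)$ and $\sigma$. Choose also a section $\theta_j$ near the node $n_j$. On $\Int(P)$, the difference $\zeta_j=\theta_j-\theta$ is a constant covector.

The section $\theta_j$ extends to a neighborhood of the whole edge $[v_j,v_{j+1}]$. So its continuations into the collar through $v_j$ and through $v_{j+1}$ agree. As $\del_t$ equals $v_j$ at $v_j$, this says $\epsilon_j+\zeta_j(v_j)=\epsilon_{j+1}+\zeta_j(v_{j+1})$. By \eqref{eq:hexagon},
\begin{equation}\label{eq:first}
\zeta_j(v_{j-1})=\epsilon_{j+1}-\epsilon_j .
\end{equation}

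Next, continue $\theta_j$ across $\Int(P)$ and out through $v_{j-1}$. Its image in $\ev(\cT)$ differs from $\sigma$ by $\epsilon_{j-1}+\zeta_j(v_{j-1})$. This number does not depend on the choice of $\theta_j$, because the stalk of $\cF$ at $n_j$ annihilates $v_{j-1}$. It is therefore locally constant in $z_1$, and so it is the same in all slices.

We compute it in the slice through $w_\nu$, where $\nu$ is the number of $(1,j)$. The torsor has a section over $Q_\nu$. By Lemma~\ref{lem:finger}(2), this gives a section along an arc that starts at $n_j$, leaves $P$ through $v_{j-1}$, and ends on an $x$-circle. At the endpoint, its image is the canonical section, which is $\sigma$. Hence
\begin{equation}\label{eq:second}
\epsilon_{j-1}+\zeta_j(v_{j-1})=0 .
\end{equation}

Equations \eqref{eq:first} and \eqref{eq:second} give $\epsilon_{j-1}+\epsilon_{j+1}=\epsilon_j$. This is the recursion \eqref{eq:hexagon}, and $v_0,v_1$ is a basis. So there is a covector $\zeta$ with $\epsilon_j=\zeta(v_j)$ for all $j$. Replace $\theta$ by $\theta-\zeta$. Then every $\epsilon_j$ is zero, and \eqref{eq:first} shows that $\zeta_j$ lies in the stalk of $\cF$ at $n_j$. Thus $\theta$ extends over all the nodes, and it maps to $\sigma$ on the collar. This proves the claim.

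\emph{Step 4: gluing.}
By Step 3, the torsor $\cT^\sigma$ has trivial monodromy along both meridians. These generate $\pi_1(N)$, so the sections of $\cT^\sigma$ over $N$ form an affine plane $\Pi$ over $\bF\,dz_1\oplus\bF\,dz_2$.

The sections of $\cF$ over a slice of $K_e$ are the multiples of $dz_e$. Hence the elements of $\Pi$ that extend over a given slice of $K_e$ form a line with direction $dz_e$, and the extension is unique. A section over a slice extends to nearby slices, so this line does not depend on the slice. Its elements therefore extend over $K_e$. The two lines, for $e=1$ and $e=2$, are not parallel. Their common point is a global section of $\cT$.
\end{proof}

\subsection{The total spaces}
Put $X=X(B)$ and $\breve X=\breve X(B)$.

\emph{Fundamental groups.}
By Theorem~\ref{thm:known}(1), $\pi_1(X)$ is a quotient of the semidirect product of the fiber lattice $\Lambda^\vee$ with $\pi_1(B_0)$. The second factor maps trivially, since the section is defined over $B=S^3$. So $\pi_1(X)$ is a quotient of the coinvariants of $\Lambda^\vee$, and it is trivial by Lemma~\ref{lem:coinvariants}. The same argument with $\Lambda$ applies to $\breve X$.

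\emph{The first Chern class.}
Outside the critical set of $f$, we have a submersion with Lagrangian fibers. There $TX\cong f^*TB\otimes\bC$, which is trivial. The critical set has codimension four, so restriction to its complement is injective on $H^2(X,\bZ)$. Hence $c_1(X)=0$.

\emph{Betti numbers.}
We use the Leray spectral sequences, as in \cite{Gro1}. Put $\mathcal{G}=i_*(\Lambda\otimes\bF)$. Since $B$ is oriented, Theorem~\ref{thm:known}(2) shows that the direct images of $\bF$ in degrees $0,1,2,3$ are
\[
\bF,\ \mathcal{G},\ \cF,\ \bF\quad\text{for }f,\qquad\qquad
\bF,\ \cF,\ \mathcal{G},\ \bF\quad\text{for }\breve f .
\]
The groups $H^0$ of $\cF$ and $\mathcal{G}$ are monodromy invariants, which are dual to coinvariants. Since $\dim\Delta=1$, their groups $H^3$ can be computed with compact supports on $B_0$, so they are coinvariants by Poincar\'e duality. All four groups vanish by Lemma~\ref{lem:coinvariants}.

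The only possible differentials are then $E_2^{1,1}\to E_2^{3,0}$ and $E_2^{0,3}\to E_2^{2,2}$. The first vanishes because there is a section. The second vanishes because the Poincar\'e dual of the section restricts to a generator on a fiber. Both spectral sequences degenerate.

With coefficients in $\bF$, we obtain $b_2(\breve X)=\dim H^1(B,\cF)$, which is $b$ by Lemma~\ref{lem:key}. We also obtain $\dim H^2(B,\mathcal{G})=b_4(\breve X)=b$. Therefore
\[
b_3(X)=2+\dim H^1(B,\cF)+\dim H^2(B,\mathcal{G})=2b+2 .
\]
By Theorem~\ref{thm:known}(1), $\chi(X)=2n$ and $\chi(\breve X)=-2n$. With $a=b+n$, this gives $b_2(X)=a$ and $b_3(\breve X)=2a+2$. None of these numbers depends on $\bF$, so the integral homology of both manifolds is torsion free.

\emph{The range of $a$.}
Substituting $m=12r^2-b$, the interval \eqref{eq:range} becomes
\[
[\,24r^2+12r+20-2b,\ \ 144r^2+12r-12b\,].
\]
For fixed $b$ and large $r$, consecutive intervals overlap. So every sufficiently large $n$ occurs. For $b=0$ they overlap for all $r\geq2$, and the first one is $[140,600]$. This completes the proof of Theorem~\ref{thm:main}. \qed

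\section{SYZ picture}

\subsection{Polarizations}
A \emph{polarization} of $B$, as in \cite{GS06,GS11}, consists of a polyhedral decomposition with vertices in $B_0$ and a multivalued strictly convex piecewise affine function on it. Such a function is given locally, up to affine functions. It is the datum needed to form the Legendre dual base. It plays the role of the gluing of moment polytopes that defines the dual stratified space in \cite{Mor}.

\begin{lemma}\label{lem:polarization}
If $b=0$, then $B$ admits no polarization.
\end{lemma}
\begin{proof}
Let $\Aff$ be the sheaf of continuous real functions on $B$ that are affine on $B_0$. Take $\bF=\bR$. On a layer, the stalks of $\cF$ along $\Delta$ are spanned by $dx$ and $dy$, so we have an exact sequence
\[
0\to\bR\to\Aff\to\cF\to0 .
\]
Lemma~\ref{lem:key} and $H^1(S^3,\bR)=0$ give $H^1(B,\Aff)=0$. A polarization would therefore be represented by a single function on $B$. This function is affine on each cell, so it attains its maximum at a vertex of the decomposition. That contradicts strict convexity.
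\end{proof}

\subsection{Proof of Theorem~\ref{thm:Reid}}
Apply Theorem~\ref{thm:main} with $b=0$ and $a=k-1$, and put $X_k=X(B)$. By Theorem~\ref{thm:known}(3) and Lemma~\ref{lem:polarization}, it remains only to identify $\breve X(B)$.

This is a closed simply connected topological $6$-manifold with $H_2=0$ and $b_3=2k$. Its Kirby--Siebenmann class lies in $H^4(\breve X(B),\bZ/2)=0$, so it is smoothable \cite{KiS}. A closed smooth $2$-connected $6$-manifold is a connected sum of copies of $S^3\times S^3$ \cite{Wal}. Hence $\breve X(B)$ is homeomorphic to $\#_k(S^3\times S^3)$. \qed

\begin{remark}
The dual manifold has $b_2=0$, so it carries no symplectic form. SYZ duality therefore does not preserve the class of symplectic manifolds, even for smooth fibrations with simple singularities. In the other direction, $b_3(X_k)=2$, so any K\"ahler Calabi--Yau structure on $X_k$ would be rigid. Thus the fibration on $X_k$ does not arise from a maximal degeneration of K\"ahler structures on it.
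\end{remark}

\end{document}
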